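# Hörmander–Mikhlin–Schur multipliers at critical smoothness

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Hörmander–Mikhlin–Schur theorem at the critical smoothness $B^{n/2}_{2,1}$, with the sharp constant $\max(p,p')^{3/2}$. For every fractional Sobolev order above $n/2$ we prove weak type $(1,1)$. On the line we determine, up to endpoints, the range of $p$ for symbols of bounded $q$-variation. The counterexample needed for this also shows that the Schatten classes $S_p$, $2<p<\infty$, fail the Littlewood–Paley–Rubio de Francia property.

## 1. Results

Write $\mu_1(A)\ge\mu_2(A)\ge\dots$ for singular values, $\|A\|_p$ for Schatten norms, $\|A\|_{1,\infty}=\sup_k k\mu_k(A)$, and $p^*=\max(p,p')$. A *symbol* is a bounded Borel function $M$ on $\mathbb R^n\times\mathbb R^n$, set to zero on the diagonal. The Schur multiplier $S_M$ multiplies kernels by $M$, and $\|S_M\|_p$ is its norm on $S_p$. All upper bounds below also hold after matrix amplification, with the same constants.

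Fix a smooth radial function $\phi$, nonincreasing in $|\xi|$, with $\phi=1$ for $|\xi|\le1$ and $\phi=0$ for $|\xi|\ge2$. Put $\psi=\phi-\phi(2\,\cdot)$. For a function space $\mathcal X$ on $\mathbb R^n$, define
$$[M]_{\mathcal X}=\sup_{k\in\mathbb Z,\ z\in\mathbb R^n}\Big(\|\psi\,M(z,z+2^k\cdot)\|_{\mathcal X}+\|\psi\,M(z+2^k\cdot,z)\|_{\mathcal X}\Big).$$
Let $\Delta_0$ and $\Delta_l$ ($l\ge1$) be the Fourier multipliers with symbols $\phi$ and $\psi(2^{-l}\cdot)$. We use three spaces:

- the Sobolev space $H^\sigma=W^{2,\sigma}$, for $\sigma>n/2$;
- the critical Besov space $B_r=B^{n/r}_{r,1}$, with norm $\sum_{l\ge0}2^{ln/r}\|\Delta_lf\|_r$;
- for $n=1$, the space $V_q$, with norm $\sup|f|+\sup_{x_0<x_1<\cdots}(\sum_i|f(x_{i+1})-f(x_i)|^q)^{1/q}$.

Elements of the first two spaces are identified with their continuous representatives.

### Previous results

Conde-Alonso, González-Pérez, Parcet and Tablate [1] proved
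$$\|S_M\|_p\le C_{n,\sigma}\,p^*[M]_{H^\sigma}\qquad(\sigma>n/2,\ 1<p<\infty).\tag{1.1}$$
This is their Theorem A′. It contains their Theorem A, which assumes pointwise bounds on $\lfloor n/2\rfloor+1$ derivatives. They also treated $W^{r,\sigma}$ with $n/r<\sigma<n/2$ in the range $|1/p-1/2|<\sigma/n$.

González-Pérez, Parcet, Pérez García and Ricard [2] refined the Sobolev condition, still at order $n/2+\varepsilon$. Tian [3] proved weak type $(1,1)$ under the pointwise integer-order condition. Chuah, Liu and Mei [4] proved a Marcinkiewicz theorem, which in dimension one corresponds to $\mathcal X=V_1$.

### New results

**Theorem 1 (critical smoothness).**

(a) If $2\le r<\infty$ and $|1/p-1/2|<1/r$, then $\|S_M\|_p\le C_{n,p,r}[M]_{B_r}$.

(b) For all $1<p<\infty$,
$$\|S_M\|_p\le C_n\,(p^*)^{3/2}\,[M]_{B^{n/2}_{2,1}}.$$

(c) The order in (b) is sharp: $\sup\{\|S_M\|_p:[M]_{B_2}\le1\}\ge c_n(p^*)^{3/2}$.

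The space $B_2$ strictly contains $\bigcup_{\sigma>n/2}H^\sigma$. The hypothesis cannot be weakened in the Besov scale, because $B^s_{r,u}$ contains locally unbounded functions when $s<n/r$, or when $s=n/r$ and $u>1$. By (c), neither the constant in (1.1) nor a weak $(1,1)$ bound survives at the critical index. For Fourier multipliers, the critical Besov condition goes back to Seeger [5].

**Theorem 2 (weak type at fractional order).** If $\sigma>n/2$, then
$$\|S_MA\|_{1,\infty}\le C_{n,\sigma}[M]_{H^\sigma}\|A\|_1.$$

This extends the endpoint theorem of [3] to the full hypothesis of (1.1), and it implies (1.1) by interpolation.

**Theorem 3 ($q$-variation).** Let $n=1$ and $1\le q<\infty$.

(a) If $|1/p-1/2|<1/(2q)$, then $\|S_M\|_p\le C_{p,q}[M]_{V_q}$.

(b) There is a symbol with $[M]_{V_q}<\infty$ and $\sup_x\|M(x,\cdot)\|_{V_q}<\infty$ such that $S_M$ is unbounded on $S_p$ whenever $|1/p-1/2|>1/(2q)$.

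For scalar Fourier multipliers the range is $|1/p-1/2|<1/q$ [6], twice as large. Part (b) shows that $B_r$ cannot be replaced by $V_r$ in Theorem 1(a). It also answers negatively the question recorded in [4] of whether rows of uniformly bounded $2$-variation suffice for all $1<p<\infty$. We do not decide the boundary exponents in Theorems 1(a) and 3.

**Corollary 4.** Let $2<p<\infty$ and $2\le u<\infty$, and let $P_I$ be the Fourier projection onto an interval $I$. There is no constant $C$ such that
$$\Big(\mathbb E\Big\|\sum_I\varepsilon_IP_If\Big\|_{L_u(\mathbb R;S_p)}^u\Big)^{1/u}\le C\|f\|_{L_u(\mathbb R;S_p)}$$
for all $f$ and all finite families of disjoint intervals, where the $\varepsilon_I$ are independent signs.

Thus UMD and type 2 do not imply the Littlewood–Paley–Rubio de Francia property. This problem is listed as open in [7, 8].

## 2. Reductions

### Finite matrices

It suffices to prove the upper bounds uniformly for matrices indexed by a finite list $\Sigma$ of points, with repetitions allowed.

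Indeed, choose an independent uniform point $x_Q$ in each dyadic cube $Q$ of side $2^{-N}$, and put $M_N=M(x_Q,x_{Q'})$ on $Q\times Q'$. The finite bounds pass to $S_{M_N}$ over $L_2(\mathbb R^n;\mathbb C^m)$, by using an orthonormal basis of functions each supported in one cube. For $A$ of finite rank, Lebesgue differentiation gives $\mathbb E\|S_{M_N}A-S_MA\|_2^2\to0$. Along suitable realizations all singular values therefore converge, and the bounds pass to $S_M$.

By duality, we may also assume $p\ge2$ in Theorems 1 and 3.

### A binary tree

We localize with adjacent dyadic grids, as in [3]. For $\vartheta\in\{0,\frac13\}^n$, the partitions
$$\mathcal D_j^\vartheta=\{2^j([0,1)^n+\nu+(-1)^j\vartheta):\nu\in\mathbb Z^n\}\qquad(j\in\mathbb Z)$$
are nested. In each coordinate, the two lattices of endpoints are $2^j/3$ apart. Hence there are smooth partitions of unity $\sum_\vartheta\eta_j^\vartheta=1$ with $|\partial^\gamma\eta_j^\vartheta|\le C_\gamma2^{-j|\gamma|}$, where $\eta_j^\vartheta$ vanishes within distance $2^j/8$ of the cube boundaries of $\mathcal D_j^\vartheta$. Then $M=\sum_\vartheta M^\vartheta$, with
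$$M^\vartheta(x,y)=\sum_k\eta_{k+4}^\vartheta(x)\,\psi(2^{-k}(x-y))\,M(x,y).\tag{2.1}$$
If the $k$-th term is nonzero, then $x$ and $y$ lie in the same cube of $\mathcal D_{k+4}^\vartheta$.

Fix $\vartheta$, and write $K=M^\vartheta$ and $\mathcal D_j=\mathcal D_j^\vartheta$. It suffices to bound $S_K$.

Bisect cubes one coordinate at a time. This gives partitions $\mathcal B_t$, $t\in\mathbb Z$, such that $\mathcal B_{nj}=\mathcal D_j$ and each box of $\mathcal B_t$ is the union of two sibling boxes of $\mathcal B_{t-1}$. Let $P_t(x)$ be the sibling of the box of $\mathcal B_{t-1}$ containing $x$. For fixed $x$, the sets $P_t(x)$ are disjoint. Each is a union of at most $2^n$ cubes of $\mathcal D_{j(t)}$, where $j(t)=\lceil t/n\rceil-1$.

**Lemma 2.1.** Let $\mathcal X$ be one of our three spaces. On $P_t(x)$, each of the functions $K(x,\cdot)$ and $K(\cdot,x)$ has the form $f(2^{-j(t)}\cdot)$ with $\|f\|_{\mathcal X}\le C[M]_{\mathcal X}$.

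*Proof.* Let $j=j(t)$ and $y\in P_t(x)$. Suppose the $k$-th term of (2.1) is nonzero at $(x,y)$ or at $(y,x)$. Then $j<k+4$ and $2^{k-1}\le|x-y|\le\sqrt n\,2^{j+1}$. So only terms with $|k-j|\le C_n$ contribute. Finally, $\mathcal X$ is translation invariant, and fixed dilations and multiplications by smooth cutoffs are bounded on it. ∎

For a matrix on $\Sigma$, let $E_t$ keep the entries $(x,y)$ with $x,y$ in a common box of $\mathcal B_t$. These maps are increasing conditional expectations, and $d_t=E_t-E_{t-1}$ keeps the entries with $y\in P_t(x)$. Only finitely many $d_t$ are nonzero, and $S_KA=\sum_td_tS_KA$. Put
$$\operatorname{Sq}(Z)=\Big(\sum_t(d_tZ)^*d_tZ\Big)^{1/2}.$$
The Burkholder–Gundy inequality of Pisier and Xu [9] states that, for $Z=\sum_td_tZ$ and $2\le p<\infty$,
$$\|Z\|_p\le C_p\max\big(\|\operatorname{Sq}(Z)\|_p,\|\operatorname{Sq}(Z^*)\|_p\big).\tag{2.2}$$

For a row vector $v$, write $|v|^2$ for the positive matrix $v^*v$, and $vf$ for the pointwise product with a function $f$. If $A$ has rows $a_x$, then
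$$\operatorname{Sq}(S_KA)^2=\sum_{x,t}\big|a_x\,K(x,\cdot)\,1_{P_t(x)}\big|^2.\tag{2.3}$$
The same formula holds for $(S_KA)^*$, with $A^*$ and $\overline{K(\cdot,x)}$ in place of $A$ and $K(x,\cdot)$. Since Lemma 2.1 is symmetric, we only need to estimate (2.3).

## 3. Two matrix inequalities

The first lemma is a case of Junge's dual Doob inequality [10]. We prove it by the doubling argument of Cotlar and Gohberg–Krein.

**Lemma 3.1.** Let $A$ be a finite rectangular matrix with rows $a_i$. Take finitely many triples $(i_\alpha,J_\alpha,w_\alpha)$, each consisting of a row index, a set of columns and a weight $w_\alpha\ge0$. Suppose that any two sets $J_\alpha$ are nested or disjoint, and that
$$\sum_{\alpha:\,i_\alpha=i}w_\alpha1_{J_\alpha}\le1\quad\text{for every }i.$$
Then the matrix $\tilde A$ with rows $\sqrt{w_\alpha}\,a_{i_\alpha}1_{J_\alpha}$ satisfies $\|\tilde A\|_p\le p\|A\|_p$ for $2\le p<\infty$.

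*Proof.* Let $\rho_p$ be the best constant over all such data. Clearly $\rho_2\le1$. Discard empty sets $J_\alpha$, and put $G=\tilde A\tilde A^*$ and $B=A\tilde A^*$.

If $J_\beta\subseteq J_\alpha$, then $G_{\alpha\beta}=\sqrt{w_\alpha}B_{i_\alpha\beta}$. If the two sets are disjoint, then $G_{\alpha\beta}=0$. Hence $G=G'+(G'')^*$, where
$$G'_{\alpha\beta}=\sqrt{w_\alpha}\,B_{i_\alpha\beta}\,1[J_\beta\subseteq J_\alpha]$$
and $G''$ is defined in the same way with strict inclusion.

The sets $\{\beta:J_\beta\subseteq J_\alpha\}$ are again nested or disjoint. They satisfy the weight condition, as one sees by evaluating the original condition at a point of $J_\beta$. The same holds for strict inclusion. So $G'$ and $G''$ both have the form $\tilde B$, and
$$\|\tilde A\|_{2p}^2=\|G\|_p\le2\rho_p\|B\|_p\le2\rho_p\|A\|_{2p}\|\tilde A\|_{2p}.$$
Thus $\rho_{2^k}\le2^{k-1}$, and interpolation gives $\rho_p\le p$. ∎

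The second lemma is in the spirit of the Chang–Wilson–Wolff inequality. Its first step adapts the trace-exponential method of Tropp [11], with Minsker's use of $e^u-1-u$. It relies on Lieb's theorem [12]: for Hermitian $H$, the map $B\mapsto\operatorname{tr}e^{H+\log B}$ is concave on positive definite matrices.

**Lemma 3.2.** Let $T$ be a linear map on matrices over $\Sigma$ with $TA=\sum_td_tTA$. Suppose that $\|\operatorname{Sq}(TA)\|_p$ and $\|\operatorname{Sq}((TA)^*)\|_p$ are at most $p\|A\|_p$ for all $A$ and all $p\ge2$. Then $\|T\|_p\le Cp^{3/2}$ for $p\ge2$, with $C$ absolute.

*Proof. Step 1: an exponential estimate.* Let $Y=\sum_ty_t$ be Hermitian, where $y_t=d_tY$. Put $Z_t=\sum_{i\le t}(y_i-y_i^2/2)$.

The matrix $H=Z_{t-1}-y_t^2/2$ is block diagonal for $\mathcal B_{t-1}$. Consider a diagonal sign matrix that is constant on each box of $\mathcal B_{t-1}$ and takes opposite values on siblings. Conjugation by it fixes $H$ and sends $y_t$ to $-y_t$. Lieb's theorem and the bound $\log\cosh u\le u^2/2$ now give
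$$\operatorname{tr}e^{Z_t}=\tfrac12\sum_\pm\operatorname{tr}e^{H\pm y_t}\le\operatorname{tr}e^{H+\log\cosh y_t}\le\operatorname{tr}e^{Z_{t-1}}.$$

So $Z=Y-\operatorname{Sq}(Y)^2/2$ satisfies $\operatorname{tr}e^Z\le\operatorname{tr}1$. Since $\operatorname{tr}Z=-\|Y\|_2^2/2$, for every integer $s\ge2$ we get
$$\operatorname{tr}(Z_+^s)/s!\le\operatorname{tr}(e^Z-1-Z)\le\|Y\|_2^2/2.$$
Use $Y\le Z_++\operatorname{Sq}(Y)^2/2$ and monotonicity of eigenvalues, and repeat the argument for $-Y$. The result is
$$\|Y\|_s\le2s\|Y\|_2^{2/s}+\|\operatorname{Sq}(Y)\|_{2s}^2.\tag{3.1}$$

*Step 2: a restricted bound.* Suppose $\|B\|_\infty\le1$ and $\operatorname{rank}B=R$. The real and imaginary parts of $TB$ have $S_2$-norm at most $2R^{1/2}$. Their square functions have $S_{2s}$-norm at most $2sR^{1/(2s)}$. Applying (3.1) to $s^{-1/2}$ times each part gives, by homogeneity,
$$\|TB\|_s\le16s^{3/2}\|B\|_\infty(\operatorname{rank}B)^{1/s}.\tag{3.2}$$

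*Step 3: interpolation.* Let $p\ge4$ be even and $b=2^p$. The sequence $\alpha_i(A)=2^i\mu_{b^i}(A)$, $i\ge0$, satisfies
$$\tfrac12\|A\|_p\le\|\alpha(A)\|_{\ell_p}\le2\|A\|_p.$$
Write $A=\sum_iA_i$, where $A_i$ carries the singular values with indices in $[b^i,b^{i+1})$. By (3.2),
$$\|TA_i\|_{p/2}\le Cp^{3/2}2^i\alpha_i(A),\qquad\|TA_i\|_{2p}\le Cp^{3/2}2^{-i/2}\alpha_i(A).$$
Since $\mu_k(Y+Z)\le\mu_{\lceil k/2\rceil}(Y)+\mu_{\lceil k/2\rceil}(Z)$, we obtain
$$\alpha_l(TA)\le C2^{-l}\sum_{i\le l}\|TA_i\|_{p/2}+C2^{l/2}\sum_{i>l}\|TA_i\|_{2p}\le Cp^{3/2}\sum_i2^{-|i-l|/2}\alpha_i(A).$$
Young's inequality proves the lemma for even $p\ge4$. The case $p=2$ is immediate, and interpolation gives the remaining exponents. ∎

## 4. Proof of Theorem 1

### Upper bounds

We use two estimates on cubes.

The first is the Plancherel–Pólya inequality. Let $\hat f$ be supported in $|\xi|\le2/\ell$, and let $Q$ run over a lattice of cubes of side $\ell$. Then
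$$\Big(\sum_Q\sup_Q|\ell^{|\gamma|}\partial^\gamma f|^r\Big)^{1/r}\le C_\gamma\ell^{-n/r}\|f\|_r.\tag{4.1}$$
Indeed, a Schwartz reproducing kernel bounds $\sup_Q|\ell^{|\gamma|}\partial^\gamma f|$ by
$$C_\gamma\ell^{-n}\int|f(y)|\,(1+\operatorname{dist}(y,Q)/\ell)^{-n-1}dy,$$
and Hölder's inequality gives (4.1).

The second replaces smooth functions by indicators. For a cube $Q$ of side $\ell$, put
$$\beta_Q(g)=\max_{\gamma\in\{0,1\}^n}\sup_Q|\ell^{|\gamma|}\partial^\gamma g|.$$
Let $\tau$ be uniform in $[0,2^J)^n$, where $J$ exceeds every $j(t)$ that occurs. For $Q\in\mathcal D_i$ with $i\le J$ and any row vector $v$, we claim that
$$|vg1_Q|^2\le8^n\beta_Q(g)^2\;\mathbb E_\tau\sum_{Q'\in\mathcal D_i+\tau}|v1_{Q\cap Q'}|^2.\tag{4.2}$$
To see this, rescale to $Q=[0,1)^n$ and apply in each variable the identity
$$g(y)=\int_0^1\big(g(0)+g'(s)1_{[s,1)}(y)\big)\,ds.$$
This writes $g1_Q=\mathbb E_\tau\sum_{Q'}c_{Q',\tau}1_{Q\cap Q'}$, with at most $2^n$ terms and $|c_{Q',\tau}|\le2^n\beta_Q(g)$. The Cauchy–Schwarz inequality gives (4.2).

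Now assume $[M]_{B_r}\le1$. Fix $x$ and $t$, put $j=j(t)$, and take $f$ from Lemma 2.1 for $K(x,\cdot)$. Let $f_l=(\Delta_lf)(2^{-j}\cdot)$. For the cubes $Q\in\mathcal D_{j-l}$ inside $P_t(x)$, define
$$\lambda_l=\Big(\sum_Q\beta_Q(f_l)^r\Big)^{1/r},\qquad b_Q=\frac{\beta_Q(f_l)}{\lambda_l},\qquad g_Q=\frac{f_l}{\beta_Q(f_l)},$$
omitting zero terms. By (4.1), $\sum_l\lambda_l\le C$. For $0\le\operatorname{Re}z\le1$, put
$$m^z_{x,t}=\sum_l\lambda_l\sum_Qb_Q^{rz/2}g_Q1_Q.$$
At $z=2/r$ this equals $K(x,\cdot)1_{P_t(x)}$. The series converges uniformly, so we may truncate it in $l$. Let $R_zA$ be the matrix with rows $a_xm^z_{x,t}$, indexed by $(x,t)$. By (2.3),
$$\|\operatorname{Sq}(S_KA)\|_p=\|R_{2/r}A\|_p.$$

If $\operatorname{Re}z=0$, then $|m^z_{x,t}|\le C1_{P_t(x)}$. Hence $\|R_zA\|_2\le C\|A\|_2$.

If $\operatorname{Re}z=1$, then $\sum_{l,Q}\lambda_l|b_Q^{rz/2}|^2=\sum_l\lambda_l\le C$. Cauchy–Schwarz and (4.2) give
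$$(R_zA)^*R_zA\le C\,\mathbb E_\tau\sum_{x,t,l}\lambda_l(x,t)\sum_{\substack{Q\in\mathcal D_{j(t)-l}\\Q\subset P_t(x)}}\ \sum_{Q'\in\mathcal D_{j(t)-l}+\tau}|a_x1_{Q\cap Q'}|^2.$$
For fixed $\tau$, the sets $Q\cap Q'$ belong to a single nested sequence of partitions. For fixed $x$, their total weight at any point is at most
$$\sum_t1_{P_t(x)}\sum_l\lambda_l(x,t)\le C.$$
Lemma 3.1 and the triangle inequality in $S_{s/2}$ therefore give
$$\|R_zA\|_s\le Cs\|A\|_s\qquad(\operatorname{Re}z=1,\ 2\le s<\infty).$$

For $r=2$, take $z=1$ and apply Lemma 3.2. This proves (b), and hence (a) for $r=2$.

For $r>2$, Stein interpolation bounds $R_{2/r}$ on $S_p$ when $\frac12-\frac1p=\frac2r(\frac12-\frac1s)$. As $s$ varies, this covers $0\le\frac12-\frac1p<\frac1r$. Now (2.2) proves (a). ∎

### Sharpness

Let $p\ge2$ and put
$$\Theta(x,y)=\sum_{i=1}^m\psi(2^ix)\phi(2^iy),$$
which is supported in $|x|,|y|\le1$. Every section of $\Theta$ is a combination of the functions $\phi(2^i\cdot)$, $i\ge1$, whose coefficients have absolute sum at most $2$. For fixed $x$ this is immediate. For fixed $y$ it follows by summation by parts, since $\phi(2^iy)$ is monotone in $i$. Moreover, Plancherel's theorem gives, for $i\ge0$,
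$$\|\phi(2^i\cdot)\|_{B_2}\le C\sum_{l\ge0}2^{(l-i)n}(1+2^{l-i})^{-n-1}\le C.$$

Let $d=\lceil p\rceil$, and let $H$ be the adjacency matrix of the hypercube $\{0,1\}^d$. Put $z_a=\sum_{h=1}^da_h10^he_1$ and
$$M(x,y)=\sum_{a,b}H_{ab}\,\Theta(x-z_a,y-z_b).$$
For fixed $x$, at most one $a$ contributes. Its $h$-th neighbour contributes only where $\big||x-y|-10^h\big|\le2$. So an annulus $2^{k-1}\le|x-y|\le2^{k+1}$ meets at most one term, and only when $k\ge2$. The same holds for fixed $y$. Therefore $[M]_{B_2}\le C_n$, uniformly in $m$ and $d$.

The restriction of $M$ to the points $z_a+2^{-i}e_1$, $1\le i\le m$, is $H\otimes U_m$, where $U_m(i,i')=1[i\le i']$. Restricting a continuous symbol does not increase its norm [13, Theorem 1.19]. Hence
$$\|S_M\|_p\ge\|S_H\|_p\,\|S_{U_m}\|_p.$$
The classical lower bound for triangular truncation [14] is $\sup_m\|S_{U_m}\|_p\ge cp$.

The eigenvalues of $H$ are the sums $\varepsilon_1+\dots+\varepsilon_d$ with $\varepsilon_h=\pm1$. Testing $S_H$ on the all-ones matrix gives
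$$\|S_H\|_p=\|S_H\|_{p'}\ge2^{-d}\|H\|_{p'}\ge2^{-d/p}\,\mathbb E|\varepsilon_1+\dots+\varepsilon_d|\ge c\sqrt p.$$
This proves (c). ∎

## 5. Proof of Theorem 2

Piecewise polynomial interpolation, and the rank count in Step 2, follow ideas of [3]. There the pieces are measured in the supremum norm. We measure them as multipliers on $S_1$, which is what a Sobolev hypothesis controls.

Assume $[M]_{H^\sigma}\le1$ and put $\delta=\sigma-n/2$. Fix an integer $D>\sigma$, and let $\mathcal P$ be the space of polynomials of degree less than $D$ in each variable.

*Step 1: decomposition.* Fix $t$, and put $j=j(t)$ and $K_t(x,y)=K(x,y)1[y\in P_t(x)]$.

For $l\ge0$, let $\Pi_l$ be tensor Lagrange interpolation by $\mathcal P$ on each cube of $\mathcal D_{j-l}$, at a fixed rescaled grid of interior nodes. Put $\Pi_{-1}=0$. The Lagrange basis functions $L_\nu$ satisfy $\sum_\nu|L_\nu|\le C$. For $m=f(2^{-j}\cdot)$ we have
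$$\Big(\sum_{Q\in\mathcal D_{j-l}}\sup_Q|m-\Pi_lm|^2\Big)^{1/2}\le C2^{-l\delta}\|f\|_{H^\sigma}.\tag{5.1}$$
Indeed, by Taylor's theorem and (4.1), the piece $\Delta_if$ contributes at most $C2^{(i-l)D}2^{ln/2}\|\Delta_if\|_2$ when $i\le l$. When $i>l$, it contributes at most $C2^{in/2}\|\Delta_if\|_2$ by (4.1). Summing these with $\|\Delta_if\|_2\le C2^{-i\sigma}\|f\|_{H^\sigma}$ gives (5.1).

With superscripts indicating the variable, define
$$K_{t,l}=(\Pi_l^x\Pi_l^y-\Pi_{l-1}^x\Pi_{l-1}^y)K_t=\Pi_l^x(\Pi_l^y-\Pi_{l-1}^y)K_t+\Pi_{l-1}^y(\Pi_l^x-\Pi_{l-1}^x)K_t.$$
These functions are supported in $\{y\in P_t(x)\}$. By Lemma 2.1 and (5.1), $K_t=\sum_lK_{t,l}$ uniformly, and
$$(\Pi_l^y-\Pi_{l-1}^y)K_t(x,y)=\sum_\nu c_\nu(x)L_\nu(y),\qquad\|c(x)\|_{\ell_2}\le C2^{-l\delta}.$$
Applying $\Pi_l^x$ changes the bound on $c$ by only a constant factor. The other term is symmetric. Thus $K_{t,l}(x,y)=\langle u_x,v_y\rangle$ for Hilbert space vectors with
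$$\sup_x\|u_x\|\,\sup_y\|v_y\|\le\omega_l:=C2^{-l\delta}.$$
Consequently $S_{K_{t,l}}$ has norm at most $\omega_l$ on both $S_1$ and $S_2$.

Put $h=n(l+1)$. Every row and column of $K_{t,l}$ belongs to $\mathcal P$ on each box of $\mathcal B_{t-h}$.

*Step 2: one residue class.* Fix $l$ and a residue class of $t$ modulo $h$. Choose $t_0$ in this class so small that $\mathcal B_{t_0}$ separates the distinct points of $\Sigma$. Put
$$\mathcal E_k=E_{t_0+kh},\qquad T_k=S_{K_{t_0+kh,\,l}},\qquad T=\sum_{k\ge1}T_k.$$
The symbols of the $T_k$ have disjoint supports. Also $T_k\mathcal E_k=T_k$ and $T_k\mathcal E_{k-1}=0$.

Let $A\ge0$ with $\operatorname{tr}A=1$, and let $\lambda>0$. We use Cuculescu's projections, as in [15]. Put $A_k=\mathcal E_kA$ and $q_{-1}=1$. For $k\ge0$, define
$$Y_k=q_{k-1}A_kq_{k-1},\qquad\pi_k=1_{(\lambda,\infty)}(Y_k),\qquad q_k=q_{k-1}-\pi_k.$$
Then $Y_k=G_k+W_k$, where $G_k=q_kA_kq_k\le\lambda$ and $W_k=\pi_kA_k\pi_k\ge\lambda\pi_k$. The projections $\pi_k$ are mutually orthogonal, so
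$$\lambda\sum_k\operatorname{rank}\pi_k\le\sum_k\operatorname{tr}W_k=\sum_k\operatorname{tr}(\pi_kA)\le1.$$
Since $\mathcal E_{k-1}Y_k=G_{k-1}$, we have
$$\|G_k-G_{k-1}\|_2^2=\operatorname{tr}G_k^2-\operatorname{tr}G_{k-1}^2+2\operatorname{tr}(G_{k-1}W_k).$$
Hence $\sum_{k\ge1}\|G_k-G_{k-1}\|_2^2\le3\lambda$. Now write
$$TA=\sum_kT_k(G_k-G_{k-1})+\sum_kT_kW_k+\sum_kT_k\big((1-q_{k-1})A_k+q_{k-1}A_k(1-q_{k-1})\big).$$
The first sum has squared $S_2$-norm at most $3\lambda\omega_l^2$. The second has $S_1$-norm at most $\omega_l$.

For the third, choose an orthonormal basis of each $\operatorname{ran}\pi_i$ consisting of vectors $\xi$ supported in single boxes of $\mathcal B_{t_0+ih}$. There are at most $1/\lambda$ such vectors in total. For $k>i$ and any matrix $B$, every column of $T_k(\xi\xi^*B)$ lies in $\mathcal P\xi$. This space has dimension at most $D^n$ and does not depend on $k$. The analogous statement holds for the rows of $T_k(B\xi\xi^*)$. So the third sum has rank at most $2D^n/\lambda$.

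It follows that $TA$ has at most $C/\lambda$ singular values exceeding $2\omega_l\lambda$. Thus $\|TA\|_{1,\infty}\le C\omega_l$.

*Step 3: summation.* Subadditivity of singular value counting functions gives
$$\Big\|\sum_iZ_i\Big\|_{1,\infty}^{1/2}\le\sum_i\|Z_i\|_{1,\infty}^{1/2}.$$
Since $\sum_ln(l+1)\omega_l^{1/2}<\infty$, we can sum over the residue classes and over $l$. A general $A$ is a combination of four positive matrices of trace at most $\|A\|_1$. ∎

## 6. Proof of Theorem 3(a)

Let $U$ be a finite rectangular symbol with ordered columns. Suppose $|U|\le1$ and each row has at most $N$ intervals of constancy. Each row is then a sum of $N$ indicators of final segments, with coefficients of modulus at most $2$. Final segments are nested, so Lemma 3.1 gives
$$\|S_U\|_s\le2Ns\qquad(2\le s<\infty).\tag{6.1}$$
Interpolating with $\|S_U\|_2\le1$ and taking $s$ large, we obtain
$$\|S_U\|_p\le C_{p,\varepsilon}N^{1-2/p+\varepsilon}\qquad(p\ge2,\ \varepsilon>0).\tag{6.2}$$

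Now let $m$ be a row with $\|m\|_{V_q}\le1$. Define $g_l$ by scanning from left to right, starting with the first value of $m$. Reset $g_l$ to the current value of $m$ whenever the two differ by more than $2^{-l/q}$. There are at most $2^l$ resets. Therefore
$$m=g_0+\sum_{l\ge1}(g_l-g_{l-1}),$$
where the $l$-th term has at most $2^{l+2}$ intervals of constancy and is bounded by $3\cdot2^{-l/q}$.

By (6.2), every symbol whose rows are bounded in $V_q$ is thus an $S_p$-multiplier when $1-2/p<1/q$. Apply this to the matrix with rows $a_x1_{P_t(x)}$, whose norm is at most $p\|A\|_p$ by Lemma 3.1. Lemma 2.1 and (2.3) then bound the square functions, and (2.2) completes the proof. ∎

## 7. The counterexample

**Proposition 7.1.** For every $N\ge1$ there is a nonzero finite matrix $A=A_0+\dots+A_{N-1}$ with ordered columns and the following properties. In each row, the supports of $A_0,\dots,A_{N-1}$ lie in successive disjoint intervals. Moreover,
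$$\Big\|\sum_j(-1)^jA_j\Big\|_4\ge\tfrac12N^{1/2}\|A\|_4,\qquad\Big\|\Big(\sum_jA_j^*A_j\Big)^{1/2}\Big\|_4\ge\tfrac12N^{1/4}\|A\|_4.$$

The construction repeatedly mixes pairs of interlacing sequences of vectors. A standard combination of Ramsey's theorem and convexity supplies enough such pairs. Write $[m]=\{1,\dots,m\}$.

**Lemma 7.2.** Given $m\ge a\ge1$, there are strictly increasing maps $\varphi_1,\dots,\varphi_R:[m]\to\mathbb N$ with the following property. For any two $a$-element subsets $T,U$ of $[m]$, some permutation $\pi$ of $[R]$ satisfies $\varphi_{\pi(i)}(T)=\varphi_i(U)$ for at least $3R/4$ indices $i$.

*Proof.* For each strictly increasing $\varphi$, put $z_\varphi=(\delta_{\varphi(T)}-\delta_{\varphi(U)})_{T,U}$. This vector lies in a finite $\ell_1$-sum of copies of the real space $\ell_1\big(\binom{\mathbb N}{a}\big)$.

A bounded functional $g$ on this sum is a finite family of bounded functions on $\binom{\mathbb N}{a}$. By Ramsey's theorem, for each $\varepsilon>0$ there is an infinite subset of $\mathbb N$ on whose $a$-subsets all these functions oscillate by less than $\varepsilon$. Hence $\inf_\varphi|g(z_\varphi)|=0$.

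By the Hahn–Banach theorem, $0$ lies in the closed convex hull of the $z_\varphi$. So some average $R^{-1}\sum_iz_{\varphi_i}$, with repetitions allowed, has norm less than $1/2$. The multisets $\{\varphi_i(T)\}_i$ and $\{\varphi_i(U)\}_i$ then share at least $3R/4$ elements. ∎

### Systems of chains

Consider a finite set $\mathcal C$, a $\mathcal C\times\mathcal C$ matrix polynomial $F(\zeta)$, and a labelling $\ell:\mathcal C\times\mathbb Z\to\mathbb R$, not necessarily injective. Let $v_{c,k}\in\ell_2(\mathcal C\times\mathbb Z)$ be the coefficient vector of row $c$ of $\zeta^kF(\zeta)$. We call $(v_{c,k})_k$ a *chain*. Write $v\prec w$ if every label on the support of $v$ is smaller than every label on the support of $w$.

These data form a *system of length $\Lambda$* if:

1. every row of $F(\zeta)$ is a unit vector whenever $|\zeta|=1$;
2. $v_{c,0}\prec v_{c,1}\prec\dots\prec v_{c,\Lambda-1}$ for every $c$.

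Put $\Phi(\zeta)=|\mathcal C|^{-1}\|F(\zeta)\|_4^4$ for $|\zeta|=1$.

**Lemma 7.3.** From a system of length $\Lambda\ge2$ one can construct a system of length $\Lambda-1$, of degree at most one higher, such that
$$\Phi_{\rm new}(\zeta)=\Phi(\zeta)+\tfrac\kappa4|1-\zeta|^2\quad\text{for some }\kappa\in[\tfrac12,1].$$

*Proof. Pairing.* For each $c$, enclose the labels of $v_{c,0},\dots,v_{c,\Lambda-1}$ in successive disjoint nondegenerate closed intervals. After an increasing change of labels, all these labels and endpoints lie in $[m]$ for some $m\ge4\Lambda$. The remaining labels play no role and may be set to $1$.

Let $T_c$ be the set of the $2\Lambda$ endpoints for chain $c$. Put
$$T'=\{4k+1,4k+2:0\le k<\Lambda\},\qquad T''=\{4k+3,4k+4:0\le k<\Lambda\}.$$
Apply Lemma 7.2 with $a=2\Lambda$. Form the direct sum of $2R$ copies of the system: a left and a right copy for each $i\in[R]$, both labelled by $\varphi_i\circ\ell$. We still call its matrix $F$. The function $\Phi$ is unchanged.

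For each $c$ there are permutations $\pi',\pi''$ such that, for at least $R/2$ indices $i$,
$$\varphi_{\pi'(i)}(T_c)=\varphi_i(T')\quad\text{and}\quad\varphi_{\pi''(i)}(T_c)=\varphi_i(T'').$$
For each such $i$, pair chain $c$ of the left copy $\pi'(i)$ with chain $c$ of the right copy $\pi''(i)$. These pairs are disjoint and cover a fraction $\kappa\ge1/2$ of all chains. Each pair $(u,w)$ interlaces:
$$u_0\prec w_0\prec u_1\prec\dots\prec u_{\Lambda-1}\prec w_{\Lambda-1}.$$
Its two chains lie in different copies. Hence its $2\times2$ principal block in $G=FF^*$ is the identity for $|\zeta|=1$.

*Mixing.* Choose a sign $\varepsilon_e$ for each pair $e$. Let $B_\varepsilon(\zeta)$ be the identity on unpaired rows, and let it act on the pair $e$ by
$$\frac1{\sqrt2}\begin{pmatrix}1&\varepsilon_e\\-\zeta&\varepsilon_e\end{pmatrix}.$$
In $B_\varepsilon F$, the chains $u,w$ are replaced by
$$\frac{u_k+\varepsilon_ew_k}{\sqrt2}\qquad\text{and}\qquad\frac{\varepsilon_ew_k-u_{k+1}}{\sqrt2}.$$
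By interlacing, both sequences are $\prec$-increasing for $0\le k\le\Lambda-2$. The rows of $B_\varepsilon F$ remain unit vectors. So $B_\varepsilon F$ is a system of length $\Lambda-1$.

For $|\zeta|=1$ we have $B_\varepsilon^*B_\varepsilon=1+\sum_e\varepsilon_eh_e$. Here $h_e$ is supported on the block of $e$, where it equals
$$\frac12\begin{pmatrix}0&1-\bar\zeta\\1-\zeta&0\end{pmatrix}.$$
Average over independent signs. Since the block of $G$ at $e$ is the identity, we get
$$\mathbb E\|B_\varepsilon F\|_4^4=\mathbb E\operatorname{tr}\big[(B_\varepsilon^*B_\varepsilon G)^2\big]=\operatorname{tr}G^2+\sum_e\operatorname{tr}(h_eGh_eG)=\operatorname{tr}G^2+\sum_e\tfrac12|1-\zeta|^2.$$
The direct sum over all choices of signs is the required system. ∎

### Proof of Proposition 7.1

Put $D=2N^2$ and $L=4(N+D)$. Start with a single chain, $F=1$ and $\ell(c,i)=i$. This is a system of any desired length. After $D$ applications of Lemma 7.3, we have a system of length $L+N$ and degree at most $D$, with
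$$\Phi(\zeta)=1+\tfrac\delta4|1-\zeta|^2,\qquad N^2\le\delta\le2N^2.$$

Let $A_j$ have rows $v_{c,s+j}$, for $c\in\mathcal C$ and $0\le s<L$. Keep the finitely many columns that occur, and order them by label, breaking ties arbitrarily. Property 2 gives the support condition.

Let $P$ be a scalar polynomial of degree less than $N$. Let $Z$ be the matrix formed by the coefficient rows of $\zeta^sPF$, for $L'$ consecutive values of $s$. Then $ZZ^*$ is block Toeplitz with symbol $\Gamma=|P|^2FF^*$. Thus
$$\|Z\|_4^4=\sum_k(L'-|k|)_+\|\hat\Gamma(k)\|_2^2.$$
The trigonometric polynomial $\Gamma$ has degree at most $N+D$. If $L'\ge L/2$, Parseval's identity therefore gives
$$\tfrac12L'|\mathcal C|\int|P|^4\Phi\ \le\ \|Z\|_4^4\ \le\ L'|\mathcal C|\int|P|^4\Phi,\tag{7.1}$$
with normalized integrals over the circle.

Take $P=1+\zeta+\dots+\zeta^{N-1}$. Then
$$\int|P|^4=\frac{2N^3+N}{3},\qquad\int|P|^4|1-\zeta|^2=\int|P\cdot(1-\zeta^N)|^2=2N.$$
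Using $|1+\zeta|^2=4-|1-\zeta|^2$, we find
$$\int|P(\zeta)|^4\Phi\le2N^3,\qquad\int|P(-\zeta)|^4\Phi\ge\delta\Big(\frac{2N^3+N}{3}-\frac N2\Big)\ge\frac{N^5}{2}.$$
By (7.1),
$$\|A\|_4^4\le2L|\mathcal C|N^3,\qquad\Big\|\sum_j(-1)^jA_j\Big\|_4^4\ge\tfrac14L|\mathcal C|N^5.$$
This gives the first inequality.

For the second, observe that $\sum_jA_j^*A_j\ge N\,Z^*Z$, where $Z$ has rows $v_{c,k}$ for $N-1\le k<L$. Apply (7.1) with $P=1$, and use $\int\Phi\ge N^2/2$. This gives
$$\Big\|\sum_jA_j^*A_j\Big\|_2^2\ge\tfrac18L|\mathcal C|N^4\ge\tfrac1{16}N\|A\|_4^4.\qquad∎$$

### Other exponents

In each row $x$, partition the columns into successive intervals $I_0(x),\dots,I_{N-1}(x)$ containing the respective supports. Let $U_N$ be the symbol equal to $(-1)^j$ on $I_j(x)$. Let $\mathcal R_N$ send a matrix with rows $b_x$ to the matrix with rows $b_x1_{I_j(x)}$, indexed by $(x,j)$.

Both $S_{U_N}$ and $\mathcal R_N$ are isometries on $S_2$. By (6.1), $\|S_{U_N}\|_s\le2sN$. Restricting each row to one interval has norm at most $2s$ by Lemma 3.1, so $\|\mathcal R_N\|_s\le2s\sqrt N$. We claim that, for $2<p<\infty$ and $\varepsilon>0$,
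$$\|S_{U_N}\|_p\ge c_{p,\varepsilon}N^{1-2/p-\varepsilon},\qquad\|\mathcal R_N\|_p\ge c_{p,\varepsilon}N^{1/2-1/p-\varepsilon}.\tag{7.2}$$

For $p\ge4$, interpolate between $2$ and $p$ and compare with Proposition 7.1.

For $2<p<4$, write $\frac14=\frac{1-\theta}p+\frac\theta s$ and interpolate between $p$ and $s$. This gives the exponent $(\frac12-\theta)/(1-\theta)$ for $S_{U_N}$, and half of it for $\mathcal R_N$. As $s\to\infty$, we have $\theta\to1-p/4$, so the first exponent tends to $1-2/p$. This proves (7.2).

### Proof of Theorem 3(b)

Regard each row of $N^{-1/q}U_N$ as a step function on $[0,1)$ with equal cells, extended by zero. These functions are uniformly bounded in $V_q$. List them, for all $N$, as $m_1,m_2,\dots$. Define $M(x,y)=m_i(y)$ for $4^i\le x<4^{i+1}$, and $M(x,y)=0$ for $x<4$.

The rows of $M$ are uniformly bounded in $V_q$. Each column has at most two jumps in any annulus $2^{k-1}\le|x-y|\le2^{k+1}$. Hence $[M]_{V_q}<\infty$.

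Testing on step kernels gives $\|S_M\|_p\ge N^{-1/q}\|S_{U_N}\|_p$ for every $N$. By (7.2), this is unbounded when $1-2/p>1/q$. Duality covers $p<2$. ∎

### Proof of Corollary 4

Let $B$ be a matrix in the domain of $\mathcal R_N$, with rows indexed by integers $x$ and columns by $y\in[m]$. Take a nonzero Schwartz function $g$ with spectrum in $(-\frac12,\frac12)$, and put
$$f(t)=g(t)\big(e^{2\pi i(mx+y)t}B_{xy}\big)_{x,y}.$$
Then $\|f(t)\|_p=|g(t)|\,\|B\|_p$.

The intervals $mx+I_j(x)+[-\frac12,\frac12)$ are disjoint. For this family, let $Y(t)=\sum_I\varepsilon_IP_If(t)$. The matrix $\mathbb E\,Y(t)^*Y(t)$ is unitarily equivalent to $|g(t)|^2(\mathcal R_NB)^*\mathcal R_NB$. By convexity,
$$\big(\mathbb E\|Y(t)\|_p^u\big)^{1/u}\ge\big\|\mathbb E\,Y(t)^*Y(t)\big\|_{p/2}^{1/2}=|g(t)|\,\|\mathcal R_NB\|_p.$$
The proposed inequality would therefore give $\sup_N\|\mathcal R_N\|_p\le C$, contradicting (7.2). ∎
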